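\documentclass[a4paper,10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\p}{\mathsf{p}}
\newcommand{\q}{\mathsf{q}}
\newcommand{\cost}[1]{\|#1\|}
\newcommand{\res}{{\restriction}}

\title{On the Invariance of the Unitary Cost Model\\ for Lamping's Abstract Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lamping's algorithm implements L\'evy-optimal reduction by local graph rewriting. It has two parts: an \emph{abstract algorithm}, which contracts redexes and duplicates nodes, and a \emph{bookkeeping} mechanism, which decides how two duplicators interact. Whether bookkeeping can be done with polynomial overhead has been open since the 1990s. We show that it can, for all untyped $\lambda$-terms. We also show that the number of abstract interactions is polynomial in the length of the leftmost-outermost derivation and the size of the normal form. The number of abstract interactions is therefore an invariant cost model, and optimal reduction can produce normal forms at most polynomially more slowly than leftmost-outermost reduction. Comparable results were known only for typed fragments that need no bookkeeping. The proof replaces brackets and croissants by labels in a free group, kept in compressed form.
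\end{abstract}

\section{Introduction}
Counting the steps of a rewriting system is a meaningful way to measure time only if the steps do not hide too much work. The usual criterion is \emph{invariance}~\cite{vEB}: the system and Turing machines must simulate each other with polynomial overhead. For the $\lambda$-calculus, Accattoli and Dal Lago proved that the number of $\beta$-steps is invariant for head reduction~\cite{ADL12}, and later for leftmost-outermost reduction~\cite{ADL16}. The same is now known for strong call-by-value~\cite{ACS,BCD}.

These strategies may repeat work. L\'evy's \emph{optimal} reduction~\cite{Levy} contracts a whole family of related redexes at once, and Lamping~\cite{Lamping} showed how to implement it on graphs. Its cost is much less understood. The number of families was proposed as a cost model~\cite{FS}, but Asperti and Mairson proved that it is not even elementarily related to time~\cite{AM}. The next candidate, discussed by Asperti~\cite{Asp96} and by Lawall and Mairson~\cite{LM96,LM97}, also counts the interactions of the duplicating nodes, called \emph{fans}. These steps and the $\beta$-steps make up the \emph{abstract algorithm}.

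The difficulty is that the abstract algorithm needs an oracle. When two fans meet, something must decide whether they annihilate or duplicate each other. The known solutions add control nodes to the graph, and their interactions, the \emph{bookkeeping}, can be exponentially more numerous than the abstract ones~\cite{AC,LM96}. Two questions have remained open (see~\cite[Section~3]{Asp17} and~\cite{GS}). Can bookkeeping be done with polynomial overhead? And can optimal reduction be guaranteed not to lose superpolynomially against ordinary reduction?

In this paper we answer both questions positively. Let $t$ have normal form $r$, and let $\cost{t}$ be the least number of abstract interactions needed to reach it. We give an algorithm that performs exactly $\cost{t}$ abstract interactions and outputs $r$ in total time polynomial in $|t|$, $\cost{t}$ and $|r|$. We also prove that $\cost{t}=O((n+|r|)^7)$, where $n$ is the length of the leftmost-outermost derivation. The dependence on $|r|$ comes from writing the result: a single node of $r$ at depth $d$ is obtained in time polynomial in $|t|$, $\cost{t}$ and $d$.

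The proof has four ingredients:
\begin{enumerate}
\item \emph{The Conflict Property.} Two different instances of the same fan always lie on opposite branches of some third fan instance. This is the key fact about $\lambda$-terms, and it is proved in Section~\ref{s:graphs}.
\item \emph{Labels in a free group.} The Conflict Property organizes the possible states of the fans into a tree. Each fan can then be labelled by a geodesic of this tree, and a prefix test on labels decides how two fans interact. This is the subject of Section~\ref{s:group}.
\item \emph{Compressed words.} Labels may be exponentially long, but each interaction adds only a constant number of rules to a grammar generating them. Section~\ref{s:algorithm} combines this with a theorem of Lohrey~\cite{Lohrey}.
\item \emph{Backtracking is shared.} Paths in the graph are long because they retrace earlier parts of themselves. Those parts have already been reduced by the time they are retraced. This gives the bound of Section~\ref{s:converse}.
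\end{enumerate}
The bookkeeping mechanism is new. We prove no bound on the control nodes of existing implementations.

\section{Optimal Reduction and Cost Models: an Informal Account}
A fan duplicates a subgraph one node at a time. As it advances it splits into several fans, and two of them annihilate when they meet. Fans that belong to different duplications must instead pass through each other.

One may try to name the fans of the initial graph and to annihilate those with equal names. This fails on
\[
(\lambda x.x\,x)\,(\lambda f.\lambda y.f\,(f\,y)).
\]
The fan $\varphi$ for $x$ duplicates the fan $\psi$ for $f$. Descendants of the two copies of $\psi$ later meet, and they must not annihilate. Lamping, and then Gonthier, Abadi and L\'evy~\cite{GAL}, solve the problem by giving each fan an integer index, which is updated by control nodes called brackets and croissants.

For terms typable in elementary or light logics, fixed names do suffice. The complexity results available so far concern these terms. Asperti, Coppola and Martini showed that the non-elementary cost of a family already arises from fans alone~\cite{ACM}. Baillot, Coppola and Dal Lago showed that the abstract algorithm respects the complexity bounds of the logics~\cite{BCDL}. Guerrini and Solieri bounded its overhead with respect to proof-net reduction by a quadratic function~\cite{GS}.

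For arbitrary terms, several implementations limit the accumulation of control nodes, among them BOHM~\cite{BOHM}, Lambdascope~\cite{Lambdascope} and $\Delta$-nets~\cite{Delta}. We know of no polynomial bound for any of them in terms of abstract interactions. The closest proposal to ours is due to Salikhmetov~\cite{Sal}, who drops control nodes, restricts to needed reduction, and records in a table the identities of fans that have met. Its correctness is stated as a conjecture.

We also give fans identities, but compute them in a group. Every initial fan $\varphi$ provides two free generators $\varphi_0,\varphi_1$, one per branch. A fan descending from $\varphi$ carries a label $c$, initially $1$, and its branch $b$ has weight $c\varphi_bc^{-1}$. When one fan duplicates another, the label of each copy is multiplied by the weight of the corresponding branch. In the example, the two copies of $\psi$ get the labels $\varphi_0$ and $\varphi_1$.

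Two fans that should annihilate may have been duplicated by the same fans in different orders. They still get the same label, essentially because $(gg'g^{-1})g=gg'$. This use of conjugation is familiar from colourings of braids~\cite{Dehornoy}. Two things remain to be shown: that fans which should not annihilate are told apart, and that one can determine which of two crossing fans duplicates the other.

\section{Sharing Graphs}\label{s:graphs}
We follow the presentation of Lamping's algorithm by Asperti and Guerrini~\cite{AG}. The term $t$ is assumed closed, since free variables can be abstracted.

A \emph{graph} consists of nodes joined by wires, with one free wire, the \emph{root}. Every node has one principal port. The \emph{proper} nodes have two auxiliary ports:
\begin{itemize}
\item a $\lambda$ has ports $\p$ (body) and $\q$ (variable);
\item an $@$ has ports $\p$ (result) and $\q$ (argument), and its principal port faces the function;
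\item a fan has ports $0$ and $1$.
\end{itemize}
The \emph{control} nodes, croissants and brackets, have one auxiliary port. All these nodes carry an \emph{index} in $\mathbb N$. \emph{Erasers} have no auxiliary port and no index.

The \emph{depth} of a subterm occurrence is the number of arguments containing it. In the initial graph $[t]$, each abstraction or application of depth $k$ gives a $\lambda$ or $@$ of index $k$, wired as in the syntax tree. Each variable occurrence of depth $k$ gives a croissant of index $k$, from which a wire climbs to the port $\q$ of its binder. When this wire passes an application $MN$ of depth $k'$, it crosses a bracket of index $k'$ if it comes from $N$. If the variable is free in both $M$ and $N$, a fan of index $k'$ then joins the wires from $M$ (port $0$) and from $N$ (port $1$). The principal ports on variable wires point towards the binder. Unused variable ports are closed by erasers.

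Two nodes joined by their principal ports form an \emph{active pair}, and interact as follows.
\begin{itemize}
\item \emph{Annihilation.} A $\lambda$ and an $@$, two fans, two brackets or two croissants with the same index disappear. Their corresponding auxiliary wires are joined.
\item \emph{Commutation.} A fan, croissant or bracket of index $i$ and a node of index $j>i$ pass through each other. A copy of each is placed on every auxiliary wire of the other, and the copies are joined crosswise. The copies of the first keep index $i$. Those of the second get index $j$, $j-1$ or $j+1$, respectively.
\item \emph{Erasure.} An eraser deletes the node it faces and propagates to its auxiliary wires.
\end{itemize}
An interaction is \emph{abstract} if both nodes are proper. The \emph{skeleton} of a graph is obtained by dropping the indices and replacing control nodes by plain wires. Annihilations and commutations involving a control node leave the skeleton unchanged. The system achieves optimal sharing, in that no two $\lambda$--$@$ interactions of a reduction belong to the same L\'evy family~\cite{Lamping,GAL,AG}.

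\subsection{Paths and Visits}\label{ss:paths}
We recall the context semantics~\cite{GAL,AG}. A \emph{context} is a finite sequence of trees over the symbols $\Box$ (of arity $0$), $0,1,\p,\q$ (of arity $1$) and $\star$ (of arity $2$). Its last tree is the infinite tree $\p^\omega$ and the others are finite. We write contexts as words, in prefix notation.

A \emph{push} is the crossing of a node from an auxiliary port to the principal port. If the node has index $k$, the push inserts one symbol just after the first $k$ trees. The symbol is the name of the port for a proper node, $\Box$ for a croissant, and $\star$ for a bracket. A \emph{pop} is the inverse crossing, and the deleted symbol selects the exit port. Pushes and pops are the \emph{letters} of a path. A push and a pop are \emph{matched} if the pop deletes the symbol inserted by the push.

An \emph{address} is a sequence $\pi=i_1\dots i_d$ of positive integers. The empty address is \emph{valid} for a term that has a head normal form. The address $i\pi$ is valid if head reduction ends in $\lambda x_1\dots x_f.\,y\,M_1\dots M_m$, with $i\le m$ and $\pi$ valid for $M_i$. Valid addresses thus name the nodes of the B\"ohm tree.

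For $\pi$ valid for $t$, the path $P_\pi$ enters $[t]$ at the root with context $\p^\omega$. When it returns to the root for the $l$-th time, with $l\le d$ and context $W\p^\omega$, it is restarted with context $W\p^{i_l-1}\q\Box\,\p^\omega$. The restarts cut $P_\pi$ into \emph{rounds} $0,\dots,d$. We write $E_l\,\p^\omega$ for the initial context of round $l$.

At the root of a subterm of depth $k$, the context consists of $k$ trees free of $\p$ and $\q$, called the \emph{log}, followed by a tree starting with $\p$ or $\q$. Consequently:
\begin{itemize}
\item[$(*)$] a $\lambda$ or $@$ letter inserts or deletes the first symbol $\p$ or $\q$ of the context, and every other letter inserts or deletes a symbol to the left of it.
\end{itemize}
So if a stretch of the path does not pop a given $\p$, it does not touch the suffix that starts at this $\p$. The stretch can be run again, in either direction, with that suffix replaced by another one. We call this a \emph{replay}.

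A \emph{visit} $v$ is a moment at which the path enters a subterm with context $L_v\,\p^\omega$, where $L_v$ is the log. Visits are numbered in chronological order. Every visit but the first has a \emph{parent}, which is an earlier visit of the immediately enclosing subterm. It has the log of its parent, with one more tree if it visits an argument. The path moves from one visit to the next as follows.
\begin{itemize}
\item From a visit $a$ of an application, it pushes $\p$ and visits the function. The visit $a$ becomes \emph{pending}.
\item From a visit $u$ of an abstraction, it pops $\p$ and visits the body. If some applications of the current round are pending, the most recent one \emph{calls} $u$ and stops being pending. Otherwise $u$ is a \emph{head abstraction} of the round.
\item A visit $w$ of a variable has an ancestor $u$ that visits its binder. The path climbs the variable wire and pushes $\q$, reaching a context $L_u\,\q e_w\,\p^\omega$. The tree $e_w$ contains the trees of $L_w$ that follow $L_u$, and one bit for each fan crossed. There are two cases.
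\begin{itemize}
\item[(a)] Some $a$ calls $u$. The stretch between the push of $a$ and the pop of $u$ leads from $L_a\,\p\p^\omega$ to $L_u\,\p\p^\omega$. The path replays it backwards, with $\q e_w\,\p^\omega$ in place of $\p\p^\omega$. It then pops $\q$ and visits the argument, with parent $a$ and log $L_a\,e_w$.
\item[(b)] The visit $u$ is the $j$-th head abstraction of round $l$. The path replays backwards the stretch from the start of round $l$ to $u$. The current round thus ends with context $E_l\,\p^{j-1}\q e_w\,\p^\omega$.

The next round, if any, starts with $E_l\,\p^{j-1}\q e_w\,\p^{i-1}\q\Box\,\p^\omega$, where $i$ is the next entry of $\pi$. It replays the same stretch forwards and descends the variable wire to the occurrence visited by $w$. Let $a$ be the $i$-th most recent application that was pending at $w$. The path replays backwards the stretch from just after the push of $a$ to $w$. It then pops $\q$ and visits the argument, with parent $a$ and log $L_a\,\Box$.
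\end{itemize}
\end{itemize}
This is the known call--return symmetry of paths. The visits are the states of Krivine's machine~\cite{Krivine,DR,ADLV}: the pending applications form its stack, and the calls to the ancestors form its environment. We use the correctness of that machine in the following form. The path $P_\pi$ is finite. The calls of round $l$ correspond one-to-one to the head $\beta$-steps performed at address $i_1\dots i_l$. The head abstractions of the round, the applications left pending and the binder of the last variable visited are those of the resulting head normal form.

\subsection{Instances and the Conflict Property}
Fix $\pi$. An \emph{instance} is a pair $\gamma=(\varphi,z)$, where $\varphi$ is a fan of $[t]$ and $z$ is a visit of the application at which $\varphi$ was introduced. We call $\varphi$ its \emph{origin} and $z$ its \emph{time}. Instances are linearly ordered by time, with ties broken arbitrarily.

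When the path climbs from a variable visit $w$ through a fan $\varphi$, we \emph{tag} the letter and its bit with the instance $(\varphi,z)$, where $z$ is the appropriate ancestor of $w$. When a wire is descended or a stretch is replayed, letters keep the tags they had originally. We write $N(\varphi,z)$ for the set of tagged bits of $L_z$.

\begin{lemma}[Order]\label{l:order}
\leavevmode
\begin{enumerate}
\item In every context of $P_\pi$, the times of the tags increase strictly from left to right.
\item In the two contexts next to a fan letter with tag $\gamma$, the bits with tags smaller than $\gamma$ are exactly those of $N(\gamma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction along the path, with two further claims. The tags met up to a visit $v$ have times smaller than $v$. If $v$ visits an argument and has parent $a$, the times in the last tree of $L_v$ lie strictly between $a$ and $v$.

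Let $w$ be a variable visit with binder $u$. Read from left to right, $e_w$ runs through the application ancestors $z$ of $w$ that come after $u$, oldest first. For each $z$ it lists the bit of the fan at $z$, if there is one. It then lists the log tree of the argument, if $w$ lies in the argument. Hence the times in $e_w$ increase and lie strictly between $u$ and $w$. The contexts along the wire are subwords of $L_u\,\q e_w\,\p^\omega$, and the bit with time $z$ is inserted right after $L_z$. This gives both points on the wire, and likewise when it is descended.

A replay whose new suffix contains $e_w$ repeats a stretch ending at $u$. All times in that stretch are smaller than $u$, and $e_w$ stays to their right. The only other replay has no tags in its suffix. So replays inherit both points. Finally, the tree added to the log at the next visit $v$ is $\Box$, or it is $e_w$ with $a<u<w<v$.
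\end{proof}

An \emph{assignment} is a partial function from instances to $\{0,1\}$, seen as a set of pairs. By Lemma~\ref{l:order}, the tagged bits of a context form an assignment. We use the same notation for a part of a context and for its assignment. Two assignments \emph{conflict} if they give different values to some instance. The \emph{shape} of a word is its subword of symbols $\p$ and $\q$.

\begin{proposition}[Conflict Property]\label{p:conflict}
\leavevmode
\begin{enumerate}
\item Distinct visits of the same subterm occurrence have conflicting logs. In particular, $N(\gamma)$ and $N(\gamma')$ conflict whenever $\gamma\ne\gamma'$ have the same origin.
\item If $w\ne w'$ are variable visits with the same binder visit, then $e_w$ and $e_{w'}$ conflict.
\item If $l\ne l'$ and $E_l$, $E_{l'}$ have the same shape, then they conflict.
\end{enumerate}
\end{proposition}
\begin{proof}
We prove Points 1 and 2, in this order, by induction on the later of the two visits.

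1) The whole term is visited only once, so both visits have parents. If the parents differ, their logs conflict by induction, and so do the extensions of these logs. Suppose the parent is the same. A function or a body is visited only immediately after its parent, so the two visits are of the argument of some $a$. If $a$ never calls, it has at most one such child, by case (b). So $a$ calls a unique $u$, and the logs are $L_a\,e_w$ and $L_a\,e_{w'}$ for earlier visits $w\neq w'$ with binder $u$. Point 2 applies.

2) Let $u$ be the binder and $M$ the smallest subterm containing both occurrences. Let $z,z'$ be the ancestors of $w,w'$ that visit $M$; they are $w,w'$ themselves if $M$ is a variable. If $z\ne z'$, then $L_z$ and $L_{z'}$ conflict by Point 1. Both are assignments extending $L_u$, so the conflicting bits lie outside $L_u$, and therefore in $e_w$ and $e_{w'}$. If $z=z'$, then $M$ is an application and the two wires enter its fan $\varphi$ by different ports. The conflict is then at $(\varphi,z)$.

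3) We use induction on the rounds. The word $E_0$ is empty. For $l>0$ we have $E_l=E_k\,\p^{j-1}\q e_w\,\p^{i-1}\q\Box$, where $k<l$ and $w$ is the last visit of round $l-1$. Decompose $E_{l'}$ in the same way. Then $j=j'$, and $E_k$, $E_{k'}$ have the same shape. If $k\ne k'$, they conflict by induction. Otherwise $w\ne w'$ have the same binder, and Point 2 applies.
\end{proof}

\subsection{The Abstract Cost}
The path $P_\pi$ can be run in any reduct of $[t]$. A path that crosses one node of an active pair crosses both, as a push followed by a pop.

\begin{lemma}[Persistence]\label{l:persist}
An interaction changes $P_\pi$ only at the occurrences of the active pair, where it cancels or swaps the two letters. Property $(*)$ and Lemma~\ref{l:order}.1 hold in all reducts. An active pair on $P_\pi$ annihilates if its letters are matched, and commutes otherwise. If it consists of two fans, their indices compare as their tags do.
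\end{lemma}
\begin{proof}
Inserting a symbol of arity $\alpha$ after $i$ trees and then deleting one after $j>i$ trees is the same as deleting after $j+\alpha-1$ trees and then inserting after $i$. This identity and its reverse are the commutation rules. Annihilation cancels an insertion against the deletion of the same symbol. Erasures do not touch the path. Letters and symbols keep their tags and their matching.

After a swap, the longer of the two contexts next to each letter has only lost the symbol of the other letter. So $(*)$ and the order of tags are preserved.

Now consider the context between the two letters of an active pair. If the indices are equal, the letters handle the same symbol and are matched. They are then of the kinds required for annihilation, since by Section~\ref{ss:paths} a $\p$ or $\q$ matched within a round involves one $\lambda$ and one $@$. If the indices differ, the node with the smaller index handles the symbol further to the left. By $(*)$ it is neither a $\lambda$ nor an $@$, so the pair commutes. For two fans, the symbol further to the left has the smaller tag.
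\end{proof}

\begin{definition}[Abstract Cost]
Let $\Pi$ be a finite prefix-closed set of valid addresses. A reduction from $[t]$ is \emph{complete} for $\Pi$ if in its last graph no path $P_\pi$ with $\pi\in\Pi$ contains an active pair. The \emph{abstract cost} $\cost{t}_\Pi$ is the least number of abstract interactions in such a reduction. If $t$ has a normal form and $\Pi$ is the set of all valid addresses, we write $\cost{t}$.
\end{definition}
Every reduction to a normal graph is complete. So $\cost{t}$ is at most the number of abstract interactions of any such reduction, whatever the strategy. Call a reduction \emph{needed} if it fires only active pairs lying on the paths of $\Pi$.

\begin{lemma}[Minimality]\label{l:min}
Needed reductions are finite and have at most $\cost{t}_\Pi$ abstract interactions. They have exactly that many if they leave no active pair of the skeleton on the paths of $\Pi$. Every active pair of the skeleton on these paths can be fired by a needed reduction with no other abstract interaction.
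\end{lemma}
\begin{proof}
Each needed interaction decreases the number of pairs formed by a push and a later pop on the paths of $\Pi$. This gives finiteness.

An active pair on a path stays there until it is fired, so every complete reduction fires it. Distinct active pairs are disjoint, so this interaction can be moved to the front. By iteration, a needed reduction is a prefix of a permutation of any complete one. This gives the upper bound. If no active pair of the skeleton is left, the reduction can be completed by control interactions alone, which gives equality.

Finally, an active pair of the skeleton is a proper push and a proper pop with only control letters in between. While there are such letters, this stretch contains an active pair involving a control node. We fire these until the two proper nodes are adjacent.
\end{proof}

We may therefore work on skeletons, provided we can compare the tags of two facing fans. From now on we omit control letters from paths.

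\section{On the Relation Between Fans and Free Groups}\label{s:group}
Let $F$ be the free group on generators $\varphi_0,\varphi_1$, for $\varphi$ ranging over the fans of $[t]$. Its elements are identified with reduced words. We proceed in three steps:
\begin{enumerate}
\item the assignments of a path form a tree whose geodesics are labelled by elements of $F$ (Section~\ref{ss:tree});
\item the label of a fan is always one of these geodesics (Section~\ref{ss:labels});
\item labels determine both the matching of fan letters and the order of the tags of crossing fans (Section~\ref{ss:transport}).
\end{enumerate}
Instances, assignments and the tree depend on the address $\pi$ and serve only in the proofs. Labels do not depend on $\pi$.

\subsection{The Tree of Assignments}\label{ss:tree}
Below, $K$ ranges over initial segments of the ordered set of instances, and $K_\gamma=\{\delta\mid\delta<\gamma\}$. We write $S\res K$ for the restriction of $S$ to $K$.

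Let $\Gamma$ be the graph whose vertices are all assignments. It has an edge
\[
S\xrightarrow{\ \varphi_b\ }S\cup\{(\gamma,b)\}
\]
whenever $\gamma$ has origin $\varphi$, $S$ is undefined at $\gamma$, and $S\res K_\gamma=N(\gamma)$. Crossed backwards, this edge has label $\varphi_b^{-1}$. The condition ignores the instances above $\gamma$. So a walk that changes only instances in $K$ remains a walk, with the same label, when the part outside $K$ is replaced by any other.

\begin{lemma}[Tree]\label{l:tree}
The graph $\Gamma$ is a tree, and the edges leaving a vertex have distinct labels. If $S$ and $S'$ agree outside $K$, the geodesic between them changes only instances in $K$.
\end{lemma}
\begin{proof}
An edge leaving $S$ with label $\varphi_b^{\pm1}$ changes an instance $\gamma$ of origin $\varphi$ with $N(\gamma)\subseteq S$. By the Conflict Property there is at most one such $\gamma$.

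We show by induction on $|K|$ that $S$ and $S'$ are joined by a walk changing only instances in $K$. Let $\gamma=\max K$. By induction we can first turn the part of $S$ below $\gamma$ into $N(\gamma)$. At most two edges then make the assignment agree with $S'$ at $\gamma$. A second use of the induction hypothesis leads to $S'$. In particular, $\Gamma$ is connected.

Suppose there is a simple cycle. Let $\gamma$ be the largest instance it changes, and $(\gamma,b)$ a pair that it adds. It must also remove this pair. The part above $\gamma$ is constant along the cycle, and at both moments the part below $\gamma$ is $N(\gamma)$. So the cycle uses the same edge twice, which is absurd.
\end{proof}

We write $[S,S']$ for the label of the geodesic from $S$ to $S'$. By Lemma~\ref{l:tree} it is a reduced word, and the label of any walk from $S$ to $S'$ reduces to it.

\subsection{Labels}\label{ss:labels}
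\begin{definition}[Labelled Skeletons]
In a \emph{labelled skeleton} each fan has an origin $\varphi$ and a \emph{label} $c\in F$. The \emph{weight} of its port $b$ is $c\varphi_bc^{-1}$. Initially each fan is its own origin and has label $1$. Copies inherit origin and label, with one exception. When two fans commute, the copy of the fan of larger index that is placed at port $b$ of the other fan has its label multiplied on the left by the weight of that port.
\end{definition}
The weight $g(\xi)$ of a fan letter $\xi$ is the weight of the auxiliary port it uses. To state what labels mean, we need one more notion.

\begin{definition}[Pointers and Good Letters]
Let $N$ be an assignment with domain in $K$. A word $h$ \emph{points to $(N,K)$ from $S$} if $h=[S\res K,N]$ and every vertex of this geodesic contains $S\res K$. A fan letter with tag $\gamma$ is \emph{good} if its label points to $(N(\gamma),K_\gamma)$ from the assignments next to it. These two assignments agree on $K_\gamma$.
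\end{definition}
Let $\xi$ be a good push from $S$ to $S'=S\cup\{(\gamma,b)\}$, with origin $\varphi$ and label $c$. Then $g(\xi)=c\varphi_bc^{-1}$ labels a walk from $S$ to $S'$. This walk turns the part below $\gamma$ into $N(\gamma)$, adds $(\gamma,b)$, and restores the part below $\gamma$. We call the reduced word $c\varphi_b$ the \emph{key} of $\xi$.

\begin{lemma}[Crossing]\label{l:cross}
Let $\xi$ be as above, and let $h'$ point to $(N,K)$ from $S'$. Put $h=g(\xi)h'$ if $\gamma\in K$, and $h=h'$ otherwise. Then $h$ points to $(N,K)$ from $S$. Moreover, $\gamma\in K$ if and only if the key of $\xi$ is a prefix of $h$.
\end{lemma}
\begin{proof}
Suppose $\gamma\notin K$. Then $S\res K=S'\res K$, so $h$ points to $(N,K)$ from $S$. The walk from $S$ with label $h$ changes only instances in $K$, whereas the walk from $S$ labelled by the key changes $\gamma$. A walk is determined by its start and its label, so the key is not a prefix of $h$.

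Suppose $\gamma\in K$, and put $U=S\res K$ and $U'=U\cup\{(\gamma,b)\}$. Consider the walk from $U$ to $U'$ with label $c\varphi_bc^{-1}$, followed by the walk from $U'$ to $N$ with label $h'$. Since $\xi$ is good, the vertices before the displayed edge $\varphi_b$ contain $U$, and they are undefined at $\gamma$. Since $\xi$ is good and $h'$ is a pointer, all vertices after this edge contain $U'$.

The geodesic from $U$ to $N$ lies within this walk, so its vertices contain $U$. Its label is $h$. The walk crosses the displayed edge exactly once, so the geodesic crosses it too. The label of the geodesic up to and including that edge is the key.
\end{proof}

\begin{lemma}[Preservation]\label{l:good}
Swapping a good push with an adjacent unmatched good pop, and updating the labels as in a commutation, gives two good letters. Consequently, in every reduct all fan letters of all paths $P_\pi$ are good.
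\end{lemma}
\begin{proof}
Let the push $\xi$ have tag $\gamma$ and the pop $\eta$ have tag $\delta$. Suppose $\gamma<\delta$. The label of $\eta$ is multiplied by $g(\xi)$, and $\eta$ remains good by the Crossing Lemma with $K=K_\delta$. The label of $\xi$ does not change, and neither does the assignment below $\gamma$ next to it. The case $\delta<\gamma$ is the same with the path read backwards.

Initially all letters are good, by Lemma~\ref{l:order}.2. By Lemma~\ref{l:persist}, at every occurrence of a commuting pair of fans, on every path, the larger index has the larger tag. So the first claim applies to all these occurrences. No interaction changes the label or the neighbouring assignments of any other fan letter.
\end{proof}

\subsection{Transport and Matching}\label{ss:transport}
The Crossing Lemma moves a pointer backwards through a push, using the order of the tags. Its second part lets us undo this move without knowing the order.

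\begin{definition}[Transport]
The \emph{transport} of $h\in F$ through the pushes $\xi_1,\dots,\xi_m$ is the word $h_m$, where $h_0=h$ and
\[
h_i=\begin{cases}
g(\xi_i)^{-1}h_{i-1}&\text{if the key of $\xi_i$ is a prefix of $h_{i-1}$,}\\
h_{i-1}&\text{otherwise.}
\end{cases}
\]
In the first case we say that the test at $\xi_i$ \emph{succeeds}.
\end{definition}

We will also transport words for wrong candidates, and the result may then fail to label a walk of $\Gamma$. To rule out accidental equalities, we let words act on assignments in a more liberal way.

Given $S$ and $\varphi$, let $\gamma$ be the instance of origin $\varphi$ with $N(\gamma)\subseteq S$. It is unique by the Conflict Property, and if there is none the action is undefined. Let $S\cdot\varphi_b$ be $S$ with the value at $\gamma$ set to $b$, overwriting any previous value. Let $S\cdot\varphi_b^{-1}$ be $S\setminus\{(\gamma,b)\}$, defined only if $(\gamma,b)\in S$. Words act letter by letter. The action has three properties.
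\begin{itemize}
\item[(i)] If $h$ labels a walk of $\Gamma$ from $S$ to $S'$, then $S\cdot h=S'$.
\item[(ii)] If $S\subseteq S'$ and $S\cdot h$ is defined, then $S'\cdot h$ is defined and contains it. Indeed, a generator selects the same instance in $S$ and in $S'$, and both operations preserve inclusion.
\item[(iii)] If $S\cdot h$ is defined and $h$ freely reduces to $\bar h$, then $S\cdot\bar h$ is defined and contains it. Indeed, $N(\gamma)$ does not involve $\gamma$, so two adjacent inverse letters select the same instance. Together they send an assignment to a subset of itself, and (ii) applies to the rest of the word.
\end{itemize}

\begin{lemma}[Transport]\label{l:transport}
Let $\xi_1,\dots,\xi_m$ be good pushes, with $\xi_i$ going from $S_{i-1}$ to $S_i$. Let $h_m$ be the transport of $h$ through them.
\begin{enumerate}
\item If $S_0\cdot h\supseteq N$, then $S_m\cdot h_m\supseteq N$.
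\item Suppose $h$ points to $(N,K)$ from $S_0$ and $h'$ points to $(N,K)$ from $S_m$. Then $h_m=h'$, each $h_i$ points to $(N,K)$ from $S_i$, and the test at $\xi_i$ succeeds exactly when the tag of $\xi_i$ is in $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
1) We have $S_i\cdot h_i\supseteq S_{i-1}\cdot h_{i-1}$ for each $i$. If the test fails, this is (ii). If it succeeds, then $S_i\cdot g(\xi_i)^{-1}=S_{i-1}$ by (i), and we conclude by (iii).

2) Apply the Crossing Lemma $m$ times, starting from $h'$. We obtain pointers $h'_i$ to $(N,K)$ from each $S_i$. Pointers are unique, so $h'_0=h$. By the second part of that lemma, each step of the transport performs the stated test and turns $h'_{i-1}$ into $h'_i$.
\end{proof}

A \emph{stack for $S$} is a sequence of consecutive good pushes leading from $\emptyset$ to $S$. It is represented only by their origins, labels and ports.

\begin{proposition}[Matching]\label{p:match}
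Let $\xi_1,\dots,\xi_m$ be a stack for $S$, and let $\eta$ be a good pop from $S$ to $S\setminus\{(\delta,b)\}$, with origin $\varphi$ and label $c$.
\begin{enumerate}
\item There is exactly one $j$ such that $\xi_j$ has origin $\varphi$ and the transport of its label through $\xi_{j+1},\dots,\xi_m$ is $c$. The push $\xi_j$ is the one that adds $(\delta,b)$.
\item In this transport, the test at $\xi_i$ succeeds exactly when the tag of $\xi_i$ is smaller than $\delta$.
\item Delete $\xi_j$. For each $i>j$ where the test fails, multiply the label of $\xi_i$ on the left by $h\varphi_bh^{-1}$, where $h$ is the word tested at $\xi_i$. The result is a stack for $S\setminus\{(\delta,b)\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Exactly one push of the stack has tag $\delta$. Its label and $c$ both point to $(N(\delta),K_\delta)$, from the assignment after that push and from $S$, respectively. By Lemma~\ref{l:transport}.2, this push satisfies the condition of Point 1, and Point 2 holds for it.

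Conversely, let $\xi_j$ satisfy the condition and have tag $\gamma$. By (i) and Lemma~\ref{l:transport}.1, we have $S\cdot c\supseteq N(\gamma)$. Since $\eta$ is good, also $S\cdot c\supseteq N(\delta)$. So $N(\gamma)$ and $N(\delta)$ do not conflict. They have the same origin, hence $\gamma=\delta$.

Point 3 describes the effect of swapping $\eta$ with $\xi_m,\dots,\xi_{j+1}$ and cancelling it against $\xi_j$. The remaining pushes are good by Lemma~\ref{l:good}.
\end{proof}

\section{Labelled Skeletons as an Implementation of Optimal Reduction}\label{s:algorithm}
The algorithm follows a path until it meets an active pair, fires it, and starts again. Instead of the context, which may be huge, it keeps only its shape and a stack for its assignment.

\begin{definition}[Labelled Reduction Algorithm]
The state is a labelled skeleton, initially that of $[t]$. A valid address $\pi$ is \emph{processed} as follows.
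\begin{enumerate}
\item Start at the root, with shape $\p^\omega$ and the empty stack.
\item Walk through the skeleton:
\begin{itemize}
\item at a $\lambda$ or $@$, push or pop the first symbol of the shape;
\item at a fan entered by an auxiliary port, append the push to the stack;
\item at a fan entered by the principal port, apply Proposition~\ref{p:match}, leave by the port of $\xi_j$, and update the stack;
\item back at the root, start the next round as prescribed by $\pi$, or stop if there is none.
\end{itemize}
\item As soon as a push is directly followed by a pop in the same round, fire this active pair and go back to step 1. Two fans annihilate if $j=m$ in Proposition~\ref{p:match}. Otherwise they commute, and the fan of the push is taken to have the smaller index exactly when the test at $\xi_m$ succeeds.
\end{enumerate}
Updates of the stack do not modify the labels in the skeleton.
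\end{definition}

\begin{theorem}[Correctness]\label{t:correct}
Processing the addresses of $\Pi$ one after the other performs the abstract interactions of a needed reduction of $[t]$, and there are exactly $\cost{t}_\Pi$ of them. The last walk made for $\pi$ determines the node of the B\"ohm tree at $\pi$.
\end{theorem}
\begin{proof}
By induction, the state is the labelled skeleton of a reduct of $[t]$. Its fan letters are good by Lemma~\ref{l:good}. By $(*)$ and Proposition~\ref{p:match}, the walk follows $P_\pi$ and maintains the shape and a stack for the current assignment; restarts do not change the assignment. By Proposition~\ref{p:match} and Lemma~\ref{l:persist}, step 3 takes the same decision as the indices would. The first claim follows from Lemma~\ref{l:min}.

Let $\lambda x_1\dots x_f.\,y\,M_1\dots M_m$ be the head normal form at $\pi$, and $d$ the length of $\pi$. In the last walk, each round consists of pops followed by pushes. So its letters are exactly those that were not matched within the round. By Section~\ref{ss:paths}, the $\lambda$ and $@$ letters of round $d$ pop the shape of $E_d\,\p^f$, push $m$ symbols $\p$, and then push a $\q$. This gives $f$ and $m$.

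It remains to find the binder of $y$, say the $j$-th head abstraction $u$ of round $l$. The final context is $E_l\,\p^{j-1}\q e_w\,\p^\omega$. Its shape gives $j$ and the shape of $E_l$. For each round $k$ such that $E_k$ has this shape, multiply the weights of the stack held at the start of round $k$. The product is $[\emptyset,E_k]$. Transport it through the final stack. We claim that the result is $1$ exactly when $k=l$.

Let $S$ be the final assignment and $K$ the set of instances with time smaller than $u$. The times in $E_l$ are smaller than $u$ and those in $e_w$ are larger, so $S\res K=E_l$. Thus $1$ points to $(E_l,K)$ from $S$, and $[\emptyset,E_l]$ does so from $\emptyset$. By Lemma~\ref{l:transport}.2, the result for $k=l$ is $1$. Conversely, if the result for $k$ is $1$, then $E_k\subseteq S$ by Lemma~\ref{l:transport}.1. So $E_k$ and $E_l$ do not conflict, and $k=l$ by Proposition~\ref{p:conflict}.3.
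\end{proof}

In particular, the algorithm has exactly the sharing of Lamping's, and it performs no abstract interaction that a complete reduction could avoid.

To bound its running time, we store group elements as \emph{straight-line programs}, that is, acyclic context-free grammars in which each nonterminal generates a single word. Lohrey~\cite{Lohrey} proved the following (see also~\cite{Schleimer}): from a straight-line program for a word over the generators of a finitely generated free group and their inverses, one can compute in deterministic polynomial time a straight-line program for its reduced form.

The rank of $F$ depends on the input, but rank two suffices. Send the $i$-th generator to $\alpha^i\beta\alpha^{-i}$. The reduced length $|h|$ of $h\in F$ is then the number of letters $\beta^{\pm1}$ in its reduced image, so it is computable in polynomial time. This gives both tests that we need: $h=h'$ if and only if $|h^{-1}h'|=0$, and $h$ is a prefix of $h'$ if and only if $|h|+|h^{-1}h'|=|h'|$.

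\begin{proposition}[Complexity]\label{p:complexity}
The addresses of $\Pi$ can be processed, and the corresponding nodes output, in time polynomial in $|t|+\cost{t}_\Pi+|\Pi|$.
\end{proposition}
\begin{proof}
We bound each quantity in turn.
\begin{itemize}
\item An interaction adds at most two nodes, so the skeleton always has size $O(|t|+\cost{t}_\Pi)$.
\item There are $\cost{t}_\Pi+|\Pi|$ walks, each with at most $|\Pi|$ rounds.
\item Up to the first active pair, a round consists of pops followed by pushes. The pops cross distinct nodes, because following principal ports from each of them retraces the round to the root. The pushes cross distinct nodes, because otherwise the path would cycle through principal ports forever. So every walk has polynomial length.
\item We keep a nonterminal for each label and one for its inverse. Every new word is a product of earlier words, their inverses and generators. An interaction adds $O(1)$ permanent rules. A walk makes polynomially many tests and adds polynomially many temporary rules. The reduced forms computed for a test are discarded after it.
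\end{itemize}
The grammar therefore has polynomial size throughout, and each test takes polynomial time.
\end{proof}

Each node tells us how many children it has, so the valid addresses can be enumerated while they are processed. A normal form $r$ has at most $|r|$ of them. We obtain:

\begin{theorem}[Invariance, Part I]\label{t:one}
There is a deterministic algorithm which, given a $\lambda$-term $t$ with normal form $r$, runs Lamping's abstract algorithm for exactly $\cost{t}$ interactions and outputs $r$. Its total running time, including bookkeeping and read-back, is polynomial in $|t|+\cost{t}+|r|$. The node of $r$ at a given address of length $d$ is computed in time polynomial in $|t|+\cost{t}+d$.
\end{theorem}

\section{Simulating Leftmost-Outermost Reduction and Turing Machines}\label{s:converse}
We have shown that the abstract cost does not underestimate time. It could still overestimate it, since commuting fans multiply. We now bound the abstract cost by the length of an ordinary derivation.

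In this section, \emph{replay} means one of the replays listed in cases (a) and (b) of Section~\ref{ss:paths}, taken as a whole. A letter of the initial path $P_\pi$ is \emph{redundant} if it lies in a replay and is matched with a letter of the same replay. All other letters are \emph{essential}. Letters keep this status during reduction.

\begin{lemma}[Sharing of Replays]\label{l:replay}
In every reduct, the first active pair of the skeleton along $P_\pi$ consists of essential letters.
\end{lemma}
\begin{proof}
Suppose it contains a redundant letter $\zeta$. In the initial path, consider the stretch between $\zeta$ and its match, both included. It is a copy, possibly reversed, of a stretch that precedes the replay and lies within one round. That earlier stretch starts with a push $\xi$ and ends with the matching pop $\eta$.

Interactions move pushes only to the right and pops only to the left. So no letter can enter a stretch that starts with a push and ends with a pop. Our two stretches cross the same nodes through the same ports. Hence every interaction rewrites them in the same way, up to reversal, and their end letters cancel at the same step.

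Since $\zeta$ is still present, so are $\xi$ and $\eta$, and $\eta$ is still to the left of $\zeta$. Somewhere from $\xi$ to $\eta$, a push is directly followed by a pop. This is an earlier active pair, a contradiction.
\end{proof}

\begin{lemma}\label{l:count}
Let $t$ reach its normal form $r$ in $n$ leftmost-outermost steps, and put $s=n+|r|$. Every path $P_\pi$ has $O(s^3)$ essential letters.
\end{lemma}
\begin{proof}
The calls of $P_\pi$ correspond to distinct steps of the derivation. Its head abstractions and the applications left pending correspond to distinct constructors of $r$. So there are at most $s$ application visits, $s$ abstraction visits and $s$ rounds.

Suppose two consecutive visits of a round are both of variables. By case (a), the binder of the second is an ancestor of the application that calls the binder of the first. It is therefore strictly earlier than the binder of the first. So a run of variable visits within a round has length at most $s$, and there are $O(s^2)$ visits in all.

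Outside replays, each visit accounts for $O(s)$ letters, because a variable wire has at most one fan for each application ancestor. Each visit also accounts for at most three replays. It remains to show that a replay has $O(s)$ essential letters.

Such a letter deletes a symbol present at the start of the replay, or inserts one present at its end. A context has at most $s$ bits, by Lemma~\ref{l:order}.1. The symbols $\p$ and $\q$ concerned are those of $E_l\,\p^{j-1}$ or of $\p^{i-1}$ in case (b), and there are none in case (a). Finally, the shape of $E_l$ has length at most $2s$. Indeed, in $E_l=E_k\,\p^{j-1}\q e_w\,\p^{i-1}\q\Box$ we have $k<l$, the number $j$ is at most the number of abstraction visits of round $k$, and $i$ is at most the number of application visits of round $l-1$. Unfolding this recursion counts each visit at most once.
\end{proof}

\begin{theorem}[Polynomial Relation]\label{t:lo}
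If $t$ reaches its normal form $r$ in $n$ leftmost-outermost steps, then $\cost{t}=O((n+|r|)^7)$. The algorithm of Theorem~\ref{t:one} therefore runs in time polynomial in $|t|+n+|r|$.
\end{theorem}
\begin{proof}
While processing $\pi$, the algorithm always fires the first active pair along $P_\pi$. By Lemma~\ref{l:replay}, this cancels or swaps two essential letters. Two given letters interact at most once, so by Lemma~\ref{l:count} there are $O(s^6)$ interactions for $\pi$. There are at most $s$ addresses, and the total number of interactions is $\cost{t}$ by Theorem~\ref{t:correct}.
\end{proof}

Accattoli and Dal Lago~\cite{ADL12} showed that if a Turing machine computes $f$ in time $T$, then there is a term $U$ such that $U\lceil x\rceil$ head-reduces to $\lceil f(x)\rceil$ in $O(T(|x|)+|x|)$ steps. Here $\lceil\cdot\rceil$ is the Scott encoding of strings, which yields normal forms of linear size. Their head reduction has the diamond property, so the leftmost-outermost derivation has the same length. Theorem~\ref{t:lo} then gives:

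\begin{theorem}[Invariance, Part II]\label{t:two}
If a Turing machine computes $f$ in time $T$, there is a term $U$ such that, for every string $x$, the term $U\lceil x\rceil$ has normal form $\lceil f(x)\rceil$ and abstract cost polynomial in $T(|x|)+|x|$.
\end{theorem}

Theorems~\ref{t:one} and~\ref{t:two} together characterize polynomial time.

\begin{corollary}
A language is in $\mathsf P$ if and only if some $\lambda$-term decides it within a polynomial number of interactions of Lamping's abstract algorithm.
\end{corollary}

\section{Conclusions}
The oracle of optimal reduction can be implemented with polynomial overhead, and the number of abstract interactions is an invariant cost model for the untyped $\lambda$-calculus. Up to a polynomial, the cost of optimal reduction is the cost of its $\beta$-steps and fan interactions, plus that of reading the input and writing the result.

Some questions remain. Our oracle needs a path from the root to the active pair. This suffices for needed reduction, which minimizes the number of interactions, but it does not cover arbitrary parallel schedules. It is also open whether the local simplification rules of BOHM or Lambdascope achieve polynomial overhead. Finally, we have made no effort to lower the degrees of the polynomials, and a practical implementation would have to avoid restarting the walk after each interaction.

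\end{document}
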